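\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\csp}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Col}{\mathbf{C}}

\title{A Complexity Dichotomy for First-Order Reducts of\\ Homogeneous Linear Orders with Unary Predicates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

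\begin{abstract}
The Bodirsky--Pinsker conjecture predicts which first-order reducts of finitely bounded homogeneous structures have a tractable constraint satisfaction problem. We prove it for all first-order reducts of homogeneous linear orders with finitely many unary predicates. This class contains all finite templates, all temporal templates, all reducts of unary structures and all templates definable in $(\Q;<)$ with constants.

One consistency algorithm covers all tractable cases. We show that a template $\A$ in the class either pp-constructs $K_3$, or $\csp(\A)$ is solved by a fixed level of cohomological consistency, run on a substructure of $\A$ whose size is linear in the number of variables. It follows that every constraint language with a quantifier-free definition in an arbitrary linear order with arbitrary unary predicates has a CSP that is in P or NP-complete.
\end{abstract}

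\section{Introduction}

For a relational structure $\A$ with a finite signature, called a template or a language, $\csp(\A)$ is the problem of deciding whether a conjunction of atomic formulas is satisfiable in $\A$. For finite $\A$ the problem is in P or NP-complete, by a theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}. Bodirsky and Pinsker conjectured the same for first-order reducts of finitely bounded homogeneous structures: the problem should be in P unless $\A$ pp-constructs the triangle $K_3$, see~\cite{BartoPinsker,Book}.

The finite dichotomy came after local consistency had been understood, and the same route has been tried for infinite templates. Wrona~\cite{Wrona} determined the relational width of first-order expansions of homogeneous graphs with bounded strict width. Bounds for further classes followed~\cite{MNPW,NPW}. Local consistency cannot reach the whole conjecture, for two reasons. The first is linear algebra. The second is order: the relation $x>\min(y,z)$ over $\Q$ has a tractable CSP without bounded width~\cite{BodirskyRydval}.

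Each reason has been dealt with on its own. Bodirsky and K\'ara~\cite{Temporal} classified the reducts of $(\Q;<)$, called temporal templates. Bodirsky and Mottet~\cite{Unary} classified the reducts of unary structures, by a reduction to finite templates through canonical polymorphisms. That reduction is not available over $(\Q;<)$. It is natural to ask for the common generalization, in which a variable has both a position and one of finitely many colours.

\begin{question}\label{q:dich}
Does the Bodirsky--Pinsker conjecture hold for reducts of homogeneous linear orders with unary predicates?
\end{question}

The two kinds of data cannot simply be separated. If $\Q$ is partitioned into two dense colours, then $\min$ preserves both of them, but the colour of $\min(x,y)$ is not determined by the colours of $x$ and $y$.

One would also like a notion of consistency that replaces relational width on the tractable side. A candidate is the cohomological $k$-consistency algorithm of \'O Conghaile~\cite{OConghaile}, which keeps a partial solution only if it extends to an integer solution of the natural linear relaxation. For an infinite template it can be run on a finite sample, in the sense of~\cite{BMT}.

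\begin{question}\label{q:alg}
Does a fixed level of this algorithm solve each tractable template in Question~\ref{q:dich}?
\end{question}

Mottet~\cite{Mottet} and Zhuk~\cite{Singleton} showed that sampling, followed by consistency and affine relaxations, solves the tractable temporal CSPs. The closest work on mixed templates is that of Bodirsky and Grzywaczyk~\cite{BG}, who use sampling to study definability in fixed-point logic for templates with a finite quotient on top of temporal parts. First-order expansions of algebraic powers of $(\Q;<)$ were classified in~\cite{Products}. For finite templates, Question~\ref{q:alg} was posed by Lichter and Pago~\cite{LichterPago}; see~\cite{Singleton,BHZ} for partial results.

\subsection{Our results}

We answer both questions positively.

\begin{flushleft}
\textbf{Main result.} \textit{Let $\A$ be a first-order reduct of a countable homogeneous linear order with finitely many unary predicates. If $\A$ pp-constructs $K_3$, then $\csp(\A)$ is NP-complete. Otherwise there is $k$ such that cohomological $k$-consistency on a sample of linear size solves $\csp(\A)$, and so $\csp(\A)$ is in P.}
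\end{flushleft}

The template need not contain the order or the predicates, and its polymorphisms need not preserve the partition into colours. Singleton predicates are allowed, so the result covers temporal constraints with constants. For quantifier-free definitions, homogeneity can be dropped (Corollary~\ref{cor:arbitrary}).

The proof uses neither the finite nor the temporal dichotomy. We transform a consistent family of partial solutions until it has a single colour at each variable, and then we construct the order. The first stage follows the case distinction for finite idempotent algebras known from~\cite{Strong,BBBKZ}. In the finite setting one of the cases, an algebra of projections, means NP-hardness. Here it need not. We show that in a tractable template it forces polymorphisms that choose a colour by comparing positions, and that these reduce the colours too (Lemma~\ref{lem:projections}).

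\subsection{Outline of the paper}

Section~\ref{sect:prelim} contains preliminaries. Section~\ref{sect:canonical} gives a normal form for the templates and describes their canonical operations. Section~\ref{sect:consistency} introduces the algorithm. Colours are fixed in Section~\ref{sect:colours} and positions in Section~\ref{sect:order}, which ends with the main theorem. Two longer proofs are in the appendices.

\section{Preliminaries}\label{sect:prelim}

We write $[n]$ for $\{1,\dots,n\}$. Operations act on tuples and assignments coordinatewise.

\subsection{Relations, languages and types}

A \emph{reduct} of $\B$ is a structure with the same domain and finitely many relations, all first-order definable in $\B$. A \emph{coloured order} is a countable homogeneous linear order with a partition into finitely many unary relations, its \emph{colours}. Finitely many arbitrary predicates can be replaced by such a partition.

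A \emph{standard structure} is a disjoint union of finitely many \emph{components}, with no relations between them and with all colours named. A component is one of the following:
\begin{itemize}
\item a \emph{point}, which forms a colour;
\item a countably infinite \emph{pure set}, which forms a colour;
\item a \emph{line}, that is, a copy of $(\Q;<)$ partitioned into finitely many dense colours.
\end{itemize}
In a coloured order, homogeneity implies that each colour is a point or a copy of $\Q$, and that two colours are either mutually dense or lie one before the other. So every coloured order is interdefinable with a standard structure. Conversely, from a standard $\B$ we get a coloured order $\B^<$ by ordering each pure set like $\Q$ and concatenating the components.

These structures are $\omega$-categorical (we include finite structures) and have quantifier elimination. The \emph{type} of a tuple is its orbit under the automorphism group. In $\B^<$ it is given by the colours and the order of the entries. Hence, if types in $\B^<$ are assigned compatibly to all subsets of size at most $3$ of a finite set, then some map from this set to $\B^<$ realizes them all.

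\subsection{The universal-algebraic approach}

We refer to~\cite{Book} for polymorphisms, pp-constructions and the following facts. A template that pp-constructs $K_3$ has an NP-hard CSP. Every $\omega$-categorical template is homomorphically equivalent to a \emph{model-complete core}. In such a core all orbits of tuples are pp-definable, and so preserved by polymorphisms. Its expansion by finitely many constants is again a model-complete core, and is pp-constructible from it.

\begin{theorem}[\cite{BartoPinsker}]\label{thm:BP}
An $\omega$-categorical model-complete core that does not pp-construct $K_3$ has a polymorphism $s$ and endomorphisms $\alpha,\beta$ such that $\alpha s(x,y,x,z,y,z)=\beta s(y,x,z,x,z,y)$ for all $x,y,z$.
\end{theorem}

Coloured orders are Ramsey structures. By~\cite{Cores}, the model-complete core of a reduct of an $\omega$-categorical homogeneous Ramsey structure is a reduct of a homogeneous substructure of it. This gives the following.

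\begin{theorem}[\cite{Cores}]\label{thm:cores}
The model-complete core of a reduct of a coloured order is a reduct of a coloured order.
\end{theorem}

Let $D$ be a finite idempotent algebra. A non-empty subuniverse $E$ \emph{absorbs} $D$ if some term operation takes a value in $E$ whenever all but at most one of its arguments are in $E$. We call $D$ \emph{absorption-free} if no proper subuniverse absorbs it. Write $f*g$ for $f(g(\bar x_1),\dots,g(\bar x_n))$, where the $\bar x_i$ are disjoint tuples of variables. Using $*$ one sees that absorption is transitive and that finitely many absorptions have a common witness. Absorption passes to images and preimages under surjective homomorphisms. Quotients and finite powers of absorption-free algebras are absorption-free. See~\cite{Absorption}.

A relation is \emph{subdirect} if it projects onto each factor. A subdirect binary relation is \emph{linked} if it is connected as a bipartite graph. An algebra $Q$ is \emph{abelian} if the diagonal is a class of a congruence of $Q^2$.

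\begin{fact}\label{fact:abelian}
Let $Q$ be a finite simple idempotent abelian algebra. Then either all its operations are projections, or $x-y+z$ is a term operation for some elementary abelian $p$-group on $Q$.
\end{fact}

Indeed, the proper subalgebras of $Q$ are singletons~\cite{Valeriote}. So $Q$ is an algebra of projections or has a Taylor term~\cite{BJK}. A finite abelian algebra with a Taylor term is affine~\cite{HM,BKS}, and simplicity makes the exponent prime.

\subsection{The constraint satisfaction problem}

An instance $\I$ of $\csp(\A)$ consists of a finite set $V$ of variables and of constraints $R(v_1,\dots,v_m)$ with $R$ a relation of $\A$. The set $\{v_1,\dots,v_m\}$ is the \emph{scope} of the constraint. A solution is a map $V\to A$ satisfying all constraints. We assume that every variable lies in some scope. We write $r$ for the maximum of $3$ and the arities of the relations of $\A$.

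\section{Canonical Operations over Reducts of Coloured Orders}\label{sect:canonical}

A reduct may forget the order on a colour, merge colours, or bend a line into a circle. Up to constants, the result is again standard.

\begin{lemma}\label{lem:presentation}
Let $\A$ be a reduct of a standard structure. Then some expansion of $\A$ by finitely many constants has the same automorphisms as a standard structure.
\end{lemma}

The proof is in Appendix~\ref{app:presentation}.

Let $\B$ be standard. An $n$-ary operation $f$ is \emph{canonical} if the type in $\B^<$ of $f(t_1,\dots,t_n)$ depends only on the types in $\B^<$ of the tuples $t_i$. It is \emph{diagonally canonical} if this type depends only on the type of the concatenation $t_1\cdots t_n$. By~\cite{Canonical}, the pointwise closure of
$\{\alpha f(\alpha_1x_1,\dots,\alpha_nx_n) : \alpha,\alpha_i\in\Aut(\B^<)\}$
contains a canonical operation. If we require $\alpha_1=\dots=\alpha_n$, it contains a diagonally canonical one. We refer to this as \emph{canonization}.

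\begin{definition}\label{def:normal}
A language $\A$ is \emph{normal} if it is a model-complete core, $\Aut(\A)=\Aut(\B)$ for a standard $\B$, and $\A$ has a diagonally canonical polymorphism $s$ such that for all tuples $x,y,z$ of equal length
\begin{equation}\label{eq:siggers}
s(x,y,x,z,y,z)\ \text{ and }\ s(y,x,z,x,z,y)\ \text{ have the same type in }\B.
\end{equation}
\end{definition}

Note that the two argument lists in~\eqref{eq:siggers} differ in every position.

\begin{proposition}\label{prop:normal}
If a reduct of a coloured order does not pp-construct $K_3$, then its model-complete core has a normal expansion by constants.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:cores}, then Lemma~\ref{lem:presentation}, and then Theorem~\ref{thm:BP} to the expansion. Endomorphisms of a model-complete core preserve types, so~\eqref{eq:siggers} holds. Diagonal canonization preserves~\eqref{eq:siggers}.
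\end{proof}

For the rest of this section let $\A$ be normal. Fix self-embeddings $e_1,\dots,e_6$ of $\B^<$ that map each infinite component into consecutive disjoint intervals. They are endomorphisms of $\A$. Substitute for each argument of $s$ an expression $e_i(x)$, so that different variables $x$ never receive the same $e_i$. The result is a canonical polymorphism, which we call a \emph{spread minor} of $s$.

On a line, a diagonally canonical polymorphism is a lattice polynomial up to ties.

\begin{lemma}\label{lem:leading}
Let $f$ be an $n$-ary diagonally canonical polymorphism and $\ell$ a line. For each $a\in\ell^n$ with all entries of one colour there is an entry $\sigma(a)$ of $a$ such that:
\begin{enumerate}
\item $\sigma(a)<\sigma(b)$ implies $f(a)<f(b)$;
\item there is a monotone Boolean function $\beta$, the same for all colours, such that $[\sigma(a)>q]=\beta([a_1>q],\dots,[a_n>q])$ whenever $q\in\ell$ is not an entry of $a$.
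\end{enumerate}
For $f=s$ the function $\beta$ is not a projection.
\end{lemma}

\begin{proof}
The order between any two colours of $\ell$ is an orbit, so $f$ preserves it. Hence $\{q\in\ell: f(q,\dots,q)<f(a)\}$ is downward closed, contains all $q<\min a$ and no $q>\max a$. Membership depends only on the type of $(q,a)$, so the supremum of this set is an entry of $a$. Call it $\sigma(a)$. Item 1 follows by choosing $q$ between $\sigma(a)$ and $\sigma(b)$.

Let $q$ be an entry of neither $a$ nor $b$, let $\sigma(a)>q$, and suppose that $a_i>q$ implies $b_i>q$. An automorphism fixing $q$ moves $a$ to some $a'$ with $a'_i<b_i$ for all $i$. Then $f(a')<f(b)$, and so $\sigma(b)\geq\sigma(a')>q$. This proves Item 2. For $f=s$, condition~\eqref{eq:siggers} gives $\beta(x,y,x,z,y,z)=\beta(y,x,z,x,z,y)$, which no projection satisfies.
\end{proof}

Call an infinite colour $P$ \emph{separable} if some canonical binary polymorphism is injective on $P^2$.

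\begin{lemma}\label{lem:binary}
\begin{enumerate}
\item On each line, a canonical binary polymorphism $f$ has a \emph{dominating} argument: a strict inequality there implies the same strict inequality between the values. On the non-separable colours of the line, $f$ depends on this argument only. (Here both arguments of $f$ have the same colour.)
\item Every pure set is separable.
\item One canonical binary polymorphism $h$ is injective on $P^2$ for all separable $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be an infinite colour. Suppose $f(a,b)=f(a',b')$ in $P$ with $a\neq a'$. Moving $a'$ slightly keeps this equality, so by canonicity $f|_{P^2}$ does not depend on the first argument. The same applies to the second argument, and $f$ is injective on the diagonal. So $f|_{P^2}$ is injective, or is an injective function of one argument.

The operation $f(e_1x,e_2y)$ acts on types like $f$, and on the pairs $(e_1x,e_2y)$ from a line the map $\sigma$ always picks the same coordinate. Item 1 follows.

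On a pure set $P$ the polymorphisms preserve $\neq$ and include all permutations. By~\eqref{eq:siggers}, $s|_{P^6}$ depends on at least two arguments. By~\cite{Equality}, such an operation locally generates, together with the permutations, a binary injection. Item 2 follows by compactness and canonization.

For Item 3, note that $f(g(x,y),g(y,x))$ is injective on $P^2$ if one of the canonical operations $f,g$ is.
\end{proof}

\section{Consistency and Sampling}\label{sect:consistency}

\begin{definition}\label{def:system}
Let $k\geq r$. A \emph{$k$-system} for an instance $\I$ is a family $H$ of finite non-empty sets $H_S\subseteq A^S$, for $S\subseteq V$ with $|S|\leq k$, such that:
\begin{enumerate}
\item $H$ is closed under restriction;
\item every $g\in H_S$ satisfies the constraints whose scope lies in $S$;
\item every $g\in H_S$ has a \emph{section}: functions $\mu_T\colon H_T\to\Z$, for $|T|\leq k$, such that $\mu_S$ is the indicator function of $g$, and $\mu_T(t)=\sum_{t'|_T=t}\mu_{T'}(t')$ whenever $T\subseteq T'$.
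\end{enumerate}
\end{definition}

By Item 3, every member of $H_S$ extends to a member of $H_T$ for $T\supseteq S$. The finiteness of the sets $H_S$ is essential: it is what gives us least values.

\begin{observation}\label{obs:systems}
\begin{enumerate}
\item A finite union of $k$-systems is a $k$-system.
\item For $g\in H_S$ let $H[g]_T=\{t|_T: t\in H_{S\cup T},\ t|_S=g\}$. If $k-|S|\geq r$, then the \emph{pinned system} $H[g]$ is a $(k-|S|)$-system.
\item Let $H^1,\dots,H^n$ be $k$-systems and let $f_v$, for $v\in V$, be maps defined on $H^1_v\times\dots\times H^n_v$. The assignments $v\mapsto f_v(g_1(v),\dots,g_n(v))$ with $g_i\in H^i_S$ form a $k$-system for any instance on $V$ whose constraints they satisfy. In particular, $f(H^1,\dots,H^n)$ is a $k$-system for $\I$ if $f$ is a polymorphism.
\end{enumerate}
\end{observation}

\begin{proof}
Item 1 is clear. For Item 2, take a section $\mu$ of an extension of $g$. Give $t\in H[g]_T$ the weight $\mu_{S\cup T}(g\cup t)$. For Item 3, multiply sections of $g_1,\dots,g_n$ and push the product forward.
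\end{proof}

The level in Item 3 does not depend on $n$. So we may combine any number of pinned systems and pay only for the largest pin. All reductions below rely on this.

Let $\A$ be a reduct of a coloured order. Its \emph{$n$-th sample} consists of all point components and, for each line with $m$ colours, an increasing sequence of $nm$ elements that runs through the colours $n$ times. Every type of $n$-tuples is realized in it.

On an instance with $n$ variables, the \emph{algorithm of level $k$} starts with all assignments of at most $k$ variables into the $n$-th sample that satisfy Item 2 of Definition~\ref{def:system}. It deletes assignments that violate Item 1 or Item 3 until there are none, and accepts if no set has become empty. Linear systems over $\Z$ are solvable in polynomial time, so for fixed $k$ the algorithm runs in polynomial time. It never deletes a restriction of a solution with values in the sample. Hence it accepts all satisfiable instances, and if it accepts then the instance has a $k$-system.

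\section{Conditions Sufficient for Fixing the Colours}\label{sect:colours}

In this section $\A$ is normal. The polymorphisms that preserve the relation ``same colour'' act on the set of colours. They make it a finite idempotent algebra $\Col$. When we apply a term operation of $\Col$ to systems, we mean a polymorphism inducing it.

For a system $H$ let $\overline H_S$ be the set of colourings of $S$ induced by $H_S$, and let $D_v(H)$ be the subuniverse of $\Col$ generated by $\overline H_v$. By Items 1 and 3 of Observation~\ref{obs:systems} we can enlarge $H$, keeping its level and all $D_v(H)$, until every $\overline H_S$ is a subuniverse of $\Col^S$. We assume this of the given system in each proof below.

\begin{definition}
A subuniverse $D$ of $\Col$ is \emph{reducible} if for every $k\geq r$ there is $K$ with the following property. Whenever an instance of $\csp(\A)$ has a $K$-system $H$, it has a $k$-system $G$ such that $D_v(G)\subseteq D_v(H)$ for all $v$, with strict inclusion for all $v$ in $V_D=\{v: D_v(H)=D\}$.
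\end{definition}

\subsection{Five kinds of algebras}

The next lemma is a variant of Zhuk's five cases~\cite{Strong}. Its proof uses arguments from~\cite{Absorption,BBBKZ}. A \emph{translation} of $f$ at position $i$ is a unary map obtained by substituting constants for all other arguments.

\begin{lemma}\label{lem:cases}
Let $D$ be a finite idempotent algebra with $|D|>1$. One of the following holds, where $Q$ denotes a quotient of $D$ with $|Q|>1$.
\begin{enumerate}
\item $D$ has a proper absorbing subuniverse.
\item There are a proper subuniverse $N$ and translations of term operations, each preserving $N$, whose composition maps $D$ into $N$.
\item All operations of some $Q$ are projections.
\item For some $Q$, each subdirect subuniverse of $Q^2$ is full or the graph of a bijection, and each subdirect subuniverse of $Q^n$ with full binary projections is full.
\item Some $Q$ has a term operation $x-y+z$ of an elementary abelian $p$-group.
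\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that there is a proper non-empty $X\subseteq D$ such that each term operation $f$ has a position $\xi(f)$ at which all translations preserve $X$. Draw an arc from $a$ to every image of $a$ under these translations. Let $N$ be the union of the sink components of this digraph. It is a subuniverse, and moving the elements into it one after another gives a composition with range in $N$. So Case 2 holds unless $N=D$. If $N=D$, there are at least two components, and $f(\bar a)$ lies in the component of $a_{\xi(f)}$. This is Case 3.

Otherwise, for each proper non-empty $X$ choose a term operation that has a translation violating $X$ at every position. By idempotence, the $*$-product $f$ of these operations has this property for all $X$. So the translations of $f$ at any position map a proper non-empty set onto a strictly larger set. Hence the $|D|$-th $*$-power $t$ of $f$ is \emph{transitive}: at each position, some translation sends any given element to any other.

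Assume that Case 1 fails, and let $Q$ be a simple quotient. Powers of $Q$ are absorption-free and $t$ is transitive on them. Let $R$ be a subdirect subuniverse of a product of two such powers.

(a) \emph{If $R$ has a full row or column, it is full.} By transitivity of $t$, the elements with a full row form an absorbing subuniverse, and likewise for columns.

(b) \emph{If any two elements on the left have a common neighbour, $R$ is full.} Suppose that any $n\geq2$ elements have one, and fix $a_3,\dots,a_{n+1}$. The pairs $(x,y)$ such that $x,y,a_3,\dots,a_{n+1}$ have a common neighbour form a reflexive subuniverse in which the row of $a_3$ is full. By (a), any $n+1$ elements have a common neighbour. So $R$ has a full column.

(c) \emph{If $R$ is linked, it is full.} Some iterated square of $R\circ R^{-1}$ is full. Apply (b) repeatedly.

If $R\leq Q^2$ is not linked, then it is a bijection, by simplicity. So if Case 4 fails, there is a non-full $R\leq Q^n$, $n\geq 3$, all of whose proper projections are full. By (c) and simplicity, each coordinate of $R$ is a function of the others. Fixing $n-3$ coordinates gives a homomorphism $Q^2\to Q$ that is a quasigroup operation. A class of its kernel is the graph of an automorphism, so $Q$ is abelian. Fact~\ref{fact:abelian} gives Case 3 or Case 5.
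\end{proof}

\subsection{Reductions by term operations}

The next proof adapts the propagation argument of Barto and Kozik~\cite{Width} and the interpolation of Baker and Pixley~\cite{BakerPixley}.

\begin{lemma}\label{lem:absorbing}
In Case 1, $D$ is reducible.
\end{lemma}

\begin{proof}
Let $u$, of arity $n\geq2$, witness all absorptions between subuniverses of $\Col$. Let $K=k+2n$. Form a graph whose nodes are the non-empty $S\subseteq V$ with $|S|\leq n$, and join $S$ to $\{v\}$ if $\{v\}\subsetneq S$. An edge carries the projection $\overline H_S\to\overline H_v$. A \emph{lift} of a walk assigns to its successive nodes $S$ members of $\overline H_S$ that are compatible along each step.

Every closed walk at $S$ has a closed lift through any given member of $\overline H_S$. To see this, keep a suitable $g\in H_S$ fixed and extend it along the walk. This uses at most $2n$ variables at a time.

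Choose a minimal family of absorbing subuniverses $E_S$ of $\overline H_S$ such that $E_S$ projects onto $E_v$ for $v\in S$. Let $t$ be a common witness, of arity $m$. For $X\subseteq E_S$ and a walk $w$ from $S$, write $X+w$ for the set of endpoints of the lifts of $w$ that start in $X$ and stay in $E$.

\emph{Claim. Let $w$ be a closed walk at $S$ with $X+w=X$. If some lift of $w$ leads from $b\in E_S$ to $a\in X$, then $b\in X$.}

Consider the digraph of all lifted steps of $w$, layered by their position modulo $|w|$. Each arc lies on a closed lift of length $|w|$. So weak components are strong, and there is $L$ such that any two elements in the same layer and component are joined by a path of length exactly $L|w|$. Take lifts of $w^{mL}$ inside $E$, one starting at $a$ and one ending at $b$. For $i\in[m]$ let $\gamma_i$ follow the first lift, cross over during the $i$-th block of $L|w|$ steps, and then follow the second. At any time at most one $\gamma_i$ is outside $E$. So $t(\gamma_1,\dots,\gamma_m)$ is a lift inside $E$ from $a$ to $b$. The claim follows.

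Suppose that some $E_v$ is not absorption-free. Consider the pairs $(S,X)$ where $X$ is a proper absorbing subuniverse of $E_S$. Draw an arc from $(S,X)$ to $(S',X+w)$ whenever $w$ is a single step from $S$ to $S'$ and $X+w$ is proper. Take a sink component.

It contains at most one pair for each node. Indeed, let $X+w_1=X'$ and $X'+w_2=X$ for closed walks $w_1,w_2$. From $b\in X'$ follow a closed lift of $w_1$ and then a lift of $w_2$ into $X$. The claim gives $b\in X$, and by symmetry $X=X'$.

Replace $E_S$ by $X$ for all pairs $(S,X)$ in the component. Preimages of proper subsets are proper, and images of proper subsets are either full or in the component. So the new family still has the projection property, which contradicts minimality.

Thus all $E_v$ are absorption-free, and $E_v\neq D$ for $v\in V_D$. For each $U\subseteq V$ we construct a $k$-system $G^U$ with colours in $D_v(H)$ everywhere and in $E_v$ for $v\in U$. If $|U|<n$, pin $H$ to an assignment with colours in $E_U$. Otherwise pick distinct $v_1,\dots,v_n\in U$ and put $G^U=u(G^{U\setminus\{v_1\}},\dots,G^{U\setminus\{v_n\}})$. Take $G=G^V$.
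\end{proof}

\begin{lemma}\label{lem:sink}
In Case 2, $D$ is reducible.
\end{lemma}

\begin{proof}
Let $K=k+1$ and start with $G=H$. For each $v\in V_D$ in turn, apply the translations to $G$, replacing each constant by $H$ pinned at $v$ to an element of that colour. This puts the colours of $v$ into $N$ and keeps those of the earlier variables there.
\end{proof}

The following proof uses pointing operations, as in~\cite{BKS}.

\begin{lemma}\label{lem:pc}
In Case 4, $D$ is reducible.
\end{lemma}

\begin{proof}
For $q\in Q$ let $b^q\in Q^n$ consist of a fixed list containing each element three times, followed by $q,q,q$. The Hamming balls of radius $1$ around the $b^q$ are disjoint. Any two tuples from these balls have, for each $q'\in Q$, a common position with entry $q'$. So the restrictions of the $n$-ary term operations to the union of the balls form a subdirect relation in which no binary projection is a bijection. This relation is full. Hence some term operation $u$ equals $q$ on the ball around $b^q$, for every $q$.

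Let $K=k+n$. Call $v,v'\in V_D$ equivalent if the image of $\overline H_{\{v,v'\}}$ in $Q^2$ is a bijection. Let $W$ be a set of representatives. For $U\subseteq W$ and $q\colon U\to Q$ we construct a $k$-system in which all colours of each $v\in U$ lie in the class $q(v)$. If $|U|<n$, the image of $\overline H_U$ is $Q^U$, and we pin. Otherwise pick distinct $v_1,\dots,v_n\in U$. Let $G^i$ be the system for $U\setminus\{v_i\}$ and the map $v\mapsto b^{q(v)}_i$, and take $u(G^1,\dots,G^n)$.

All colourings obtained lie in $\overline H$. So for $U=W$ each variable of $V_D$ has its colours in a single class.
\end{proof}

\begin{lemma}\label{lem:affine}
In Case 5, $D$ is reducible.
\end{lemma}

This is the only place where the integer weights are needed. We regard the maps $f_v$ of Observation~\ref{obs:systems}(3) as the unknowns of a larger instance. We retract the types of its solutions onto a nilpotent algebra of $p$-power order, where a section can be corrected, degree by degree, to a solution. The proof is in Appendix~\ref{app:affine}.

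\subsection{Algebras of projections}

\begin{lemma}\label{lem:projections}
In Case 3, $D$ is reducible.
\end{lemma}

\begin{proof}
Every spread minor of $s$ acts on $Q$ as a projection. We say that it \emph{selects} the corresponding variable. Let $s(e_1x_1,\dots,e_6x_6)$ select $x_i$. Substitute $e_1x,e_2y,e_3z$ for $x,y,z$ in the two terms of~\eqref{eq:siggers}. The resulting spread minors select the same variable. So one of them selects a variable that does not stand at its position $i$. In this minor, rename the variable at position $i$ to $x$ and the other two to $y$.

We have labelled the six positions by $x$ and $y$. An \emph{arrangement} is an ordered partition of the positions into blocks with a constant label. It defines a binary spread minor, which uses $e_j$ on the $j$-th block. We have found one arrangement selecting $x$ and one selecting $y$.

Any two arrangements are connected by steps of two kinds. A \emph{merge} unites two adjacent blocks with the same label, or undoes this. A \emph{swap} exchanges two adjacent blocks with different labels. So there are minors $\varphi$ selecting $x$ and $\varphi'$ selecting $y$ that differ by one step. Recall that the colour of $s(\bar a)$ depends only on the colours and the order of the entries of $\bar a$.

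Suppose that the step is a merge, by symmetry of two blocks labelled $y$. For any set $Z$ of colours there are self-embeddings $e,e'$ of $\B^<$, with ranges in the interval of the merged block, such that on infinite components $e(b)=e'(b)$ if the colour of $b$ is in $Z$, and $e(b)<e'(b)$ otherwise. Use them on the two blocks. Fix a class $q\in Q$. For suitable $Z$ we obtain a polymorphism whose value at $(a,b)$ has the colour of $\varphi'(a,b)$ if the colour of $b$ lies in $q$, and that of $\varphi(a,b)$ otherwise. It induces an operation of $\Col$ that maps both $(q,q')$ and $(q',q)$ to $q$, for $q'\neq q$. This is not a projection, a contradiction.

So the step is a swap. Let $\prec$ be the order of $\B^<$ if in $\varphi$ the swapped $x$-block precedes the swapped $y$-block, and the reverse order otherwise. Let $X\subseteq A$ be finite and $c\in X$. On each component, let the two blocks share an interval. Embed the $x$-block into the gap between the images of $\{b\in X: b\preceq c\}$ and $\{b\in X:b\succ c\}$ under the embedding of the $y$-block. This gives a polymorphism $f_c$ such that for all $a\in A$ and $b\in X$,
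\[
f_c(a,b)\text{ has the colour of }
\begin{cases}\varphi'(a,b)&\text{if }b\preceq c,\\ \varphi(a,b)&\text{if }b\succ c.\end{cases}
\]

Now let $K=k+1$ and let $X$ be the set of values of $H$. For $v\in V_D$ let $c(v)$ be the $\prec$-least element of $H_v$. List $V_D$ so that $c(v_1)\succeq\dots\succeq c(v_n)$, and put
\[
G^0=H,\qquad G^j=f_{c(v_j)}\bigl(G^{j-1},\,H[v_j\mapsto c(v_j)]\bigr).
\]
These are $k$-systems. Their colours at $v$ lie in $D_v(H)$, because $\varphi$ and $\varphi'$ induce operations of $\Col$. Step $j$ puts all colours of $v_j$ into the class of the colour of $c(v_j)$. At a later step $j'$, the second argument $b\in H_{v_j}$ satisfies $b\succeq c(v_j)\succeq c(v_{j'})$. Either $b\succ c(v_{j'})$, and the class is kept, or $b=c(v_j)$, and the same class is written again. So $G^n$ is as required.
\end{proof}

The treatment of a merge resembles the mashups of~\cite{Unary}. We can now combine the five cases.

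\begin{proposition}\label{prop:colours}
For every $k\geq r$ there is $K$ such that each instance of $\csp(\A)$ with a $K$-system has a $k$-system in which every variable takes values of a single colour.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:cases}--\ref{lem:projections}, every subuniverse of $\Col$ with more than one element is reducible. Reduce them one at a time, in order of decreasing size. The number of reductions depends only on $\A$.
\end{proof}

\begin{corollary}\label{cor:boolean}
For every $r$ there is $k_r\geq r$ such that a Boolean instance with a $k_r$-system has a solution, provided that its relations have arity at most $r$ and are preserved by an operation depending on at least two arguments.
\end{corollary}

\begin{proof}
By Post's classification~\cite{Post}, the operation generates conjunction, disjunction, majority or minority. Each of these generates an operation satisfying~\eqref{eq:siggers} with equality~\cite{Siggers}. So the language of all its invariant relations of arity at most $r$ is normal, with two points as components. Apply Proposition~\ref{prop:colours}.
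\end{proof}

The four operations are idempotent, so the instance may also prescribe values of variables.

\section{Constraint Languages Solved by Sampling and Consistency}\label{sect:order}

\subsection{Instances with fixed colours}

We construct the order from the bottom up. The shuffle and the choice of bottom sets follow Bodirsky and K\'ara~\cite{Temporal}. The difference is that we have several lines, and that the colours of one line may behave differently.

\begin{proposition}\label{prop:order}
Let $\A$ be normal. If an instance of $\csp(\A)$ has a $(k_r+3)$-system in which every variable takes values of a single colour, then it has a solution.
\end{proposition}

\begin{proof}
\emph{Equalities.} Let $h$ be as in Lemma~\ref{lem:binary}. Combine, by iterating $h$, all systems obtained by pinning at most two variables. We get a $(k_r+1)$-system $H$ in which two variables of a separable colour are either always equal or always distinct. In the first case call them \emph{twins}. This is an equivalence relation.

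For a constraint $C$ with scope $S$, let $L_C$ be the set of assignments $S\to A$ that satisfy $C$, give each variable its colour, and identify two variables of a separable colour exactly if they are twins. Then $H_S\subseteq L_C$, and $L_C$ is invariant under $\Aut(\B)$. By Lemma~\ref{lem:binary}, a canonical binary polymorphism preserves $L_C$, and on each line the result has the type of the dominating argument.

\emph{Shuffles.} Fix a line $\ell$ and let $V_\ell$ be the set of variables with a colour on $\ell$. The monotone function $\beta$ that Lemma~\ref{lem:leading} assigns to $s$ is neither constant nor a projection. So fixing all but two of its arguments $i,j$ gives a conjunction or a disjunction. After reversing $\ell$ if necessary, $\sigma(a)=\min(a_i,a_j)$ whenever the other entries lie below or above both $a_i$ and $a_j$, as prescribed by the fixed values.

We claim the following for $a,b\in L_C$ and a set $J\subseteq S\cap V_\ell$ of the form $\{v:b(v)\leq q\}$.
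\begin{quote}
$(*)$ Some member of $L_C$ has the type of $b$ on $J$, has the type of $a$ on $S\setminus J$, and puts $J$ strictly below the rest of $S\cap V_\ell$.
\end{quote}
Let $\varphi$ be a spread minor with $y$ at position $j$ and $x$ elsewhere, in which the intervals are placed as just described and that of $i$ immediately precedes that of $j$. Let $\varphi'$ have these two intervals swapped. On $\ell$ the argument $x$ dominates $\varphi$, and $y$ dominates $\varphi'$.

Apply $s$ to copies of $a$ and $b$ placed as in $\varphi$, except that the copy of $b|_J$ is moved just below the interval of $i$. The result $t$ has the type of $\varphi'(a,b)$ on $J$ and that of $\varphi(a,b)$ on $S\setminus J$. By Lemma~\ref{lem:leading} it puts $J$ first. So $t\in L_C$ is as required on $\ell$. On another line it has the type of $a$ if $x$ dominates $\varphi$ there. Hence $\varphi(t,a)$ proves $(*)$.

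\emph{Bottom sets.} Let $U\subseteq V_\ell$ be non-empty and closed under twins. We claim that there is a non-empty $J\subseteq U$, of one colour and closed under twins, such that for each constraint $C$ the set $J\cap S$ is empty or is the set of minimal variables of $b|_{S\cap U}$ for some $b\in L_C$.

Let $c$ be the least value that $H$ gives to a variable of $U$, say to $v_0$, and let $P$ be its colour. If $P$ is separable, let $J$ be the twin class of $v_0$ and take $b$ from $H[v_0\mapsto c]$.

Suppose that $P$ is not separable. Let $R_C\subseteq\{0,1\}^{S\cap U}$ consist of the zero tuple and the indicators of those sets of minimal variables of some $b|_{S\cap U}$, $b\in L_C$, that have colour $P$. Consider the Boolean instance on $U$ with the constraints $R_C$ and $v_0=1$. Mapping $c$ to $1$ and all other values to $0$ turns $H[v_0\mapsto c]$ into a $k_r$-system for it. A solution is the indicator of a suitable $J$. By Corollary~\ref{cor:boolean} it remains to find an operation preserving all $R_C$ that depends on at least two arguments.

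For $\chi\in\{0,1\}^6$ and $c'>c$ in $P$, let $a^\chi$ have $c$ where $\chi$ is $1$ and $c'$ elsewhere. If $\sigma(a^\chi)=c$, then $s(a^\chi)$ does not depend on $c'$, by Lemma~\ref{lem:binary}(1) applied to a spread minor. Put $g(\chi)=1$ if $s(a^\chi)$ is least among all $64$ values, and $g(\chi)=0$ otherwise. Then $g(\chi)=1$ implies $\sigma(a^\chi)=c$. So $g$ does not depend on $c'$, it is not constant, and $g(0,\dots,0)=0$.

Moreover, $g$ is not a projection. Otherwise, on $\{c,c'\}^3$ the two terms of~\eqref{eq:siggers} would attain their minima on different sets. Hence $g$ depends on at least two arguments.

Take $\chi^1,\dots,\chi^6\in R_C$ and $a\in L_C$ with $a>c$ on $S\cap U$. By $(*)$ and homogeneity there are $b^1,\dots,b^6\in L_C$ such that, on $S\cap U$, the assignment $b^m$ equals $c$ on the support of $\chi^m$ and $a$ elsewhere. Put $t=s(b^1,\dots,b^6)$. By Lemma~\ref{lem:leading}, the support of $g(\chi^1,\dots,\chi^6)$ is empty or is the set of minimal variables of $t|_{S\cap U}$. The assignment $t$ may identify variables of a separable colour that are not twins. Apply $h$ to $t$ and $a$, with $t$ in the argument dominating on $\ell$. The result lies in $L_C$, and a minimal set of colour $P$ is unchanged. So $g$ preserves $R_C$, and the claim is proved.

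\emph{The solution.} Removing bottom sets repeatedly, we partition $V_\ell$ into $J_1,\dots,J_n$. Fix $C$ and start from any $a\in L_C$. For $m=n,\dots,1$ with $J_m\cap S\neq\emptyset$, apply $(*)$ with the witness $b$ for $J_m$ and with $q$ its value on $J_m\cap S$. We obtain a member of $L_C$ that is constant on each $J_m\cap S$ and orders these sets increasingly. Its type on the other components is unchanged, so we can do this for all lines in turn.

Choose an assignment on $V$ that gives each variable its colour, realizes these weak orders on the lines, and identifies exactly the twins on the pure sets. On each scope it has the type of a member of $L_C$. So it is a solution.
\end{proof}

\subsection{The Main Result}

\begin{theorem}\label{thm:main}
Let $\A$ be a reduct of a coloured order. If $\A$ pp-constructs $K_3$, then $\csp(\A)$ is NP-complete. Otherwise the algorithm of some level $k$ solves $\csp(\A)$, and $\csp(\A)$ is in P.
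\end{theorem}

\begin{proof}
The problem is in NP, since a solution can be guessed in the sample. This gives the first statement.

Suppose that $\A$ does not pp-construct $K_3$. Let $\A'$ be the normal expansion of its model-complete core from Proposition~\ref{prop:normal}. By Propositions~\ref{prop:colours} and~\ref{prop:order} there is $k$ such that every instance of $\csp(\A')$ with a $k$-system has a solution. If the algorithm of level $k$ accepts an instance of $\csp(\A)$, then a homomorphism from $\A$ to the core maps the computed $k$-system to one over $\A'$. So there is a solution in the core, and hence in $\A$. Conversely, the algorithm accepts all satisfiable instances.
\end{proof}

\begin{corollary}\label{cor:arbitrary}
Let $\A$ have finitely many relations, each with a quantifier-free definition in a linear order with arbitrary unary predicates. Then $\csp(\A)$ is in P or NP-complete.
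\end{corollary}

\begin{proof}
Let $\Sigma$ be the finite set of Boolean atoms of the predicates used. The problem depends only on the defining formulas and on the set $W\subseteq\Sigma^*$ of words spelled by finite increasing sequences. This set is closed under subwords and directed. Every such set is a finite concatenation of sets of the forms $\{\varepsilon,a\}$ and $\Gamma^*$, with $a\in\Sigma$ and $\emptyset\neq\Gamma\subseteq\Sigma$~\cite{KabilPouzet}. Replace each factor by a point or a line, respectively, with its own colours. The same formulas, with each letter read as the union of its copies, define a reduct of a coloured order with the same CSP.
\end{proof}

\section{Summary and Future Work}

We proved that:
\begin{enumerate}
\item the Bodirsky--Pinsker conjecture holds for all reducts of homogeneous linear orders with unary predicates, and
\item each of them that does not pp-construct $K_3$ is solved by sampling and a fixed level of cohomological consistency.
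\end{enumerate}
Our level depends on the template, and we have not tried to minimize it. In view of~\cite{Wrona,MNPW}, one may ask whether it can be bounded in terms of the coloured order alone.

The general conjecture is not settled here. A natural next class is that of all structures interpretable in $(\Q;<)$. Lemma~\ref{lem:projections} uses that a position determines a colour, and this fails already for finite covers of $(\Q;<)$.

\appendix

\section{Proof of Lemma~\ref{lem:presentation}}\label{app:presentation}

The gluing of orders below is in the spirit of Simon~\cite{Simon}.

A \emph{presentation} of $\A$ is a standard structure $\B$ of which $\A$ is a reduct. Equivalently, tuples with the same $\B$-type have the same $\A$-type. We write $\equiv$ for equality of $\A$-types. Every model $M$ of the theory of $\B$ carries the relations of $\A$ as well.

Call the non-algebraic complete $1$-types of $\B$ over $M$ \emph{places}. A place is a pure set, or a colour together with a cut of its line in $M$. A cut with an empty side is an \emph{end}, and other cuts are \emph{inner}. Two distinct places \emph{clash} if they have the same $\A$-type over $M$. A clash gives equivalences $(F,x)\equiv(F,x')$ for finite $F\subseteq M$. These then hold for all configurations with the same $\B$-types; we call this \emph{transport}. In particular, clashes not involving inner cuts do not depend on $M$.

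Choose a presentation that minimizes, lexicographically,
\begin{itemize}
\item the number $n_1$ of ordered pairs of colours, equal or not, on a common line;
\item the number $n_2$ of pure sets;
\item the number $n_3$ of ends that carry a clashing place.
\end{itemize}

\paragraph{Step 1: no clash involves an inner cut.}
Let a place of colour $P$ at an inner cut clash with another place.

If the other place has the same cut, then by transport any single element can be recoloured between the two colours without changing $\A$-types. Merging the colours lowers $n_1$.

Suppose that the other place is in another component, or that infinitely many elements lie between the two cuts. By transport, all elements of $P$ outside a finite set $F$ have the same $\A$-type over $F$. Splitting off $P$ as a pure set lowers $n_1$.

It follows that the places at an irrational cut of a line of $\B$ clash with nothing. Fix such a cut and a sufficiently saturated and homogeneous elementary extension. Its $\A$-automorphisms over $B$ preserve the set of elements of each colour in the cut. Call colours $X,Y$ of the line \emph{bound} if these automorphisms preserve the order between $X$-elements and $Y$-elements in the cut. This relation is symmetric, and transitive by density.

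If $X,Y$ are not bound, then by transport, transposing adjacent elements of these colours in a finite tuple never changes its $\A$-type. If they are bound, then by compactness it sometimes does. Suppose that some pair is not bound. Make each class of bound colours a separate line, and each remaining colour a pure set. This lowers $n_1$. So all pairs are bound.

It remains to exclude two cuts separated by a single element $a$. Passing to the model $M\setminus\{a\}$ shows that the two places have the same colour $P$. By transport, $P$ is then not bound to the colour of $a$, a contradiction.

\paragraph{Step 2: automorphisms respect neighbouring places.}
Let $N$ be a model and $a$ an element of an infinite component. A place over $N$ is \emph{next to} $a$ if its cut is immediately left or right of $a$. This holds exactly if its $\A$-type agrees over $N\setminus\{a\}$ with a different non-algebraic $\A$-type. Indeed, if two places restrict to distinct clashing places over $N\setminus\{a\}$, then by Step 1 they are ends or pure sets, and they clash over $N$ too.

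Two places next to $a$ lie on the same side exactly if pairs of distinct realizations have more than one $\A$-type over $N$. Here we use that all colours of a line are bound.

Both descriptions refer only to $\A$. So let $\alpha$ be an $\A$-automorphism of $N$ with $\alpha a$ in an infinite component. Then $a$ lies on a line if and only if $\alpha a$ does. In that case $\alpha$ maps the places on each side of $a$ bijectively onto the places on one side of $\alpha a$.

\paragraph{Step 3: there are no clashes.}
Two clashing pure sets can be merged, which lowers $n_2$. For any other clash, choose realizations $a,a'$ of the two places over $B$, and an $\A$-automorphism $\alpha$ over $B$ of an elementary extension $N$ with $\alpha a=a'$. By Step 2, both places lie at ends $e,e'$ of lines $\ell,\ell'$. Restricting the places on one side of $a$ to $B$, we get a bijection $\pi$ between the colours of $\ell$ and $\ell'$ such that $(X,e)$ and $(\pi X,e')$ have the same $\A$-type for all $X$.

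If $\ell\neq\ell'$, join the lines at $e$ and $e'$ and identify $X$ with $\pi X$. The entries of a tuple that lie on $\ell'$ can be moved to $\ell$ one at a time, preserving both the $\A$-type and the type in the new structure. So the latter is a presentation, with smaller $n_1$.

If $e,e'$ are the two ends of one line, make an element $c$ of it a point component and join the two halves at $e$ and $e'$ in the same way. The new ends are the cuts next to $c$, which carry no clash by Step 1. This keeps $n_1,n_2$ and lowers $n_3$.

Finally let $e=e'$ be, say, the right end, so that $a,a'$ have different colours $P,P'$. Let $d'$ be any tuple, in a further extension, whose entries realize places on the side of $a'$ corresponding to the right side of $a$. Let $d$ be its preimage under an extension of $\alpha$. For finite $F\subseteq B$ we have $(F,a,d)\equiv(F,a',d')$, and so $(F,d)\equiv(F,d')$. By transport, $(F,a,d)\equiv(F,a,d'')$, where $d''$ is a copy of $d'$ to the right of $a$. Hence $(F,a,d'')\equiv(F,a',d')$ for arbitrary $F$ and $d'$. So a place of colour $P$ at an inner cut clashes with a place of colour $P'$ at the same cut or at the right end. This contradicts Step 1.

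\paragraph{Step 4: the constants.}
Now the $\A$-type of an element over $B$ determines its $\B$-type. By compactness, the colours are definable in $\A$ over a finite set $C$. Add to $C$ two elements of each line, and let $\alpha\in\Aut(\A,C)$.

Identify a line with $\Q$ and fix one of its colours. The compact space of $1$-types over $B$ with this colour maps continuously onto $[-\infty,\infty]$. By Step 2, $\alpha$ permutes the fibres of this map. So the restriction of $\alpha$ to the line extends to a homeomorphism of $[-\infty,\infty]$. It fixes two elements and hence is increasing.

Thus $\Aut(\A,C)=\Aut(\B,C)$, and $(\B,C)$ is interdefinable with a standard structure. $\square$

\section{Proof of Lemma~\ref{lem:affine}}\label{app:affine}

A ternary operation $d$ on $\Fp^n$ is \emph{triangular} if its $i$-th coordinate has the form $x_i-y_i+z_i+h_i$, where $h_i$ depends only on the coordinates of $x,y,z$ with index below $i$. We first solve instances preserved by such operations. Instances over the dihedral group of order $8$ were solved by a higher-level affine relaxation in~\cite{BHZ}. The step with derivatives below is the classical argument that a Hopf subalgebra of a truncated polynomial algebra is generated by linear forms.

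\begin{lemma}\label{lem:triangular}
For every prime $p$ and every $n$ there is $k$ with the following property. Let each variable of an instance with binary constraints range over some $\Fp^{n'}$, $n'\leq n$, with a triangular operation $d$, and let these operations preserve the constraints. If the instance has a $k$-system, then it has a solution.
\end{lemma}

\begin{proof}
Give the $i$-th coordinate of each variable the weight $w_i=1+3(p-1)\sum_{j<i}w_j$. Write $\Fp$-valued functions of all coordinates as polynomials with exponents below $p$. Let $F_t$ be the space of those of weighted degree at most $t$. Substituting $d(x,y,z)$ does not raise the degree, and on the top-degree part it acts as the substitution of $x-y+z$. All functions of two variables lie in $F_W$, where $W=2(p-1)\sum_{i\leq n}w_i$.

Let $M_t$ be the space of linear functionals on $F_t$ that vanish on all products $gh$ with $\deg g+\deg h\leq t$, where $g$ is a function on the scope of a constraint that vanishes on its relation. For $k=W+3$, a section reduced modulo $p$ gives $\mu\in M_W$ with $\mu(1)=1$.

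We show by induction on $m\leq W$ that some $\mu\in M_W$ agrees on $F_m$ with evaluation at an assignment $a$. For $m=W$ this $a$ is a solution. The case $m=0$ is done, so let $\mu$ and $a$ agree on $F_{m-1}$. Put $b=W-m$.

For $1\leq j\leq m$ let $N_j$ consist of the members of $M_{j+b}$ vanishing on $F_{j-1}$. The \emph{symbol} of a functional $\alpha$ vanishing on $F_{j-1}$ is
\[
\bar\alpha=\sum_{\deg x^\nu=j}\alpha(x^\nu)\,\xi^\nu/\nu!\ \in\ \Fp[\xi]/(\xi_1^p,\xi_2^p,\dots),
\]
with one indeterminate $\xi_i$ for each coordinate $x_i$, of the same weight. Let $\Lambda_j$ be the space of symbols of members of $N_j$.

\emph{Derivatives.} Let $\alpha\in N_j$ and let $x_i$ have weight $w<j$. Then $f\mapsto\alpha((x_i-a_i)f)$ lies in $N_{j-w}$ and has symbol $\partial\bar\alpha/\partial\xi_i$. The same holds, with $j=m$, for the error $\varepsilon(f)=\mu(f)-f(a)$, because $\varepsilon((x_i-a_i)f)=\mu((x_i-a_i)f)$.

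\emph{Products.} Let $\alpha\in N_j$ and $\alpha'\in N_{j'}$ with $j+j'\leq m$. Extend the functionals arbitrarily to all functions, and put $\gamma(f)=(\alpha\otimes\mu\otimes\alpha')(f\circ d)$. Then $\gamma$ vanishes on $F_{j+j'-1}$. By the binomial theorem its symbol is $\bar\alpha\bar\alpha'$.

We check that $\gamma\in M_{j+j'+b}$. Take a product $gh$ for a relation $R$. Choose a basis of the functions on the scope that is adapted both to the degree filtration and to the subspace vanishing on $R$. The function $g\circ d$ vanishes on $R^3$. So it is a combination of products $g_1(x)g_2(y)g_3(z)$ of basis elements, of total degree at most $\deg g$, in which some $g_i$ vanishes on $R$. Multiply by a monomial $h_1(x)h_2(y)h_3(z)$ of $h\circ d$, and put $t_i=\deg g_i+\deg h_i$. If $t_1<j$ or $t_3<j'$, then $\alpha$ or $\alpha'$ kills the term. Otherwise $t_1\leq j+b$, $t_2\leq b$ and $t_3\leq j'+b$, and the factor whose $g_i$ vanishes on $R$ is killed. Hence $\Lambda_j\Lambda_{j'}\subseteq\Lambda_{j+j'}$.

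\emph{Correction.} Let $L$ be the span of the linear forms in $\Lambda_1,\dots,\Lambda_m$. Let $P$ be homogeneous of degree $j\leq m$ with all partial derivatives in $\Fp[L]$. Write $P$ in a homogeneous basis of the linear forms that extends a basis of $L$. Exponents are below $p$. So if a non-linear monomial of $P$ involved a basis form outside $L$, then some derivative would too. Therefore $P$ is a linear form plus a combination of products from $L$, and the latter lies in $\Lambda_j$.

By induction on $j$ this gives $\Lambda_j\subseteq\Fp[L]$. Applied to $\bar\varepsilon$, it gives $\alpha\in N_m\subseteq M_W$ such that $\bar\varepsilon-\bar\alpha$ is linear. Then $\mu-\alpha$ agrees on $F_m$ with an assignment that differs from $a$ only in coordinates of weight $m$.
\end{proof}

Next we find triangular operations. The argument is the analysis of minimal sets of affine type from tame congruence theory~\cite[Chapters 4 and 13]{HM}; we include the version we need.

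Let $T$ be a finite algebra with one ternary operation $m$. A \emph{polynomial} is an expression built from variables, $m$ and constants from $T$. Reading $m$ as $x-y+z$ and the constants as $0$ turns a polynomial $f$ into a linear form $\kappa(f)$ over $\Fp$.

\begin{lemma}\label{lem:minimal}
There are a unary polynomial $e$ and a ternary polynomial $d$ such that $e\circ e=e$ on $T$, $\kappa(e)=x$ and $\kappa(d)=x-y+z$. Moreover, in every homomorphic image $T'$ of $T$, the polynomial $d$ is an idempotent operation on $e(T')$, and is triangular under some bijection of $e(T')$ with a power of $\Fp$.
\end{lemma}

\begin{proof}
Take a unary polynomial with $\kappa\neq0$ and smallest range. Some power $e$ of it satisfies $e\circ e=e$ and $\kappa(e)=x$. Put $U=e(T)$. From now on we compose all polynomials with $e$ and restrict them to $U$. By minimality, a unary polynomial with $\kappa\neq0$ permutes $U$.

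Fix $o\in U$. Then $x\cdot y=e(m(x,o,y))$ is a quasigroup operation. Its divisions are polynomials, obtained by iterating a translation $p\,|U|!-1$ times. Put $d(x,y,z)=(x/(y\backslash y))\cdot(y\backslash z)$. Then $d(x,y,y)=d(y,y,x)=x$ and $\kappa(d)=x-y+z$.

A unary polynomial with $\kappa=0$ has a constant power. Indeed, if $g$ is a power with $g\circ g=g$, then $d(x,g(x),o)$ is a permutation that is constant on the range of $g$.

These properties pass to every quotient $U'$ of $U$, in particular to $e(T')$. We prove by induction on $|U'|$ that $d$ is triangular on $U'$. Let $\theta$ be a minimal non-trivial congruence of $U'$.

A unary $f$ with $\kappa(f)=0$ is constant on $\theta$-classes. Otherwise let $a\,\theta\,b$ and $f(a)\neq f(b)$. The pairs $(gf(a),gf(b))$, for unary polynomials $g$, form a reflexive compatible relation. It is a congruence because $d$ is a Maltsev operation, so it equals $\theta$. Hence some $gf$ fixes both $a$ and $b$, although it has a constant power.

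It follows that two polynomials $f,g$ of any arity with $\kappa(f)=\kappa(g)$ agree on a product of $\theta$-classes as soon as they agree at one of its points. Indeed, $d(f,g,o)$ is constant there, and $d$ is injective in its first argument.

Let $N$ be the class of $o$, and put $x+a=d(x,o,a)$. By the last paragraph, $N$ is an elementary abelian $p$-group, and
\[
d(x+a,y+b,z+c)=d(x,y,z)+(a-b+c)\qquad(x,y,z\in U',\ a,b,c\in N).
\]
The maps $a\mapsto x+a$ and $x'\mapsto d(x',x,o)$ are injective, so the first is a bijection from $N$ onto the class of $x$. Choosing representatives identifies $U'$ with $U'/\theta\times N$, and the induction step follows.
\end{proof}

We turn to Lemma~\ref{lem:affine}. Let $\lambda\colon D\to Q$ be the quotient map. By canonization there is a canonical polymorphism $m$ that acts on $Q$ as $x-y+z$. For any finite set $\Sigma$, it acts on the types in $\B^<$ of maps $\Sigma\to A$, compatibly with restriction. All types below are types in $\B^<$.

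Let $H$ be a $K$-system with $K\geq k+r$. Let $H^1,\dots,H^n$ be all systems obtained from $H$ by pinning at most $r$ variables. Put $\Omega_v=H^1_v\times\dots\times H^n_v$, let $\Omega$ be the disjoint union of these sets, and let $\rho\colon\Omega\to V$ send $\Omega_v$ to $v$.

Call $f\colon\Omega\to A$ \emph{valid} if it maps each $\Omega_v$ to elements with colours in $D_v(H)$, and the family defined by $f$ in Observation~\ref{obs:systems}(3) satisfies the constraints. Validity depends only on the types of the restrictions of $f$ to sets of size at most $r$, and it is preserved by $m$. We need a valid $f$ such that, for each $v\in V_D$, the colours of $f(\Omega_v)$ have a single image under $\lambda$.

The $n$ coordinate projections $\Omega\to A$ are valid. Let $T$ be the finite algebra that their types generate under $m$. For $\Sigma\subseteq\Omega$ with $|\Sigma|\leq r$, let $T_\Sigma$ be its image under restriction. For $g\in H_{\rho(\Sigma)}$, the type of $g\circ\rho|_\Sigma$ lies in $T_\Sigma$, because this map is the restriction of the projection belonging to $H[g]$.

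Take $e$ and $d$ from Lemma~\ref{lem:minimal}. At a point of $\rho^{-1}(V_D)$ they act on $Q$ as $x$ and $x-y+z$, up to additive constants. These constants are zero, since $e\circ e=e$ and $d(u,u,u)=u$ on $e(T)$.

Form an auxiliary instance whose variables are the sets $\Sigma$, with domains $e(T_\Sigma)$. Its constraints say that
\begin{itemize}
\item the types chosen for $\Sigma'\subseteq\Sigma$ are compatible, and
\item two points of the same $\Omega_v$, $v\in V_D$, get colours with the same image under $\lambda$.
\end{itemize}
They are binary and preserved by $d$. The sizes of the domains are bounded in terms of $\A$. So Lemma~\ref{lem:triangular} applies with a level $k'$ depending only on $\A$ and $D$.

Let also $K\geq rk'$. For $\Sigma_1,\dots,\Sigma_j$ with $j\leq k'$ and $g\in H_{\rho(\Sigma_1\cup\dots\cup\Sigma_j)}$, assign to $\Sigma_i$ the image under $e$ of the type of $g\circ\rho|_{\Sigma_i}$. These assignments satisfy the auxiliary constraints, and sections of $H$ push forward to them. So they form a $k'$-system, and the auxiliary instance has a solution.

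Since $r\geq3$, the types in this solution are realized by a single map $f\colon\Omega\to A$. Each of them is the restriction of the type of a valid map, so $f$ is valid. It defines a $k$-system in which the colours of each $v\in V_D$ lie in one fibre of $\lambda$. This fibre is a proper subuniverse of $D$. $\square$

\end{document}
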